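\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{df}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Maps}{Maps}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Norm}{N}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\tor}{{\mathrm{tor}}}
\newcommand{\an}{{\mathrm{an}}}
\newcommand{\lra}{\longrightarrow}
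\newcommand{\noi}{\noindent}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\wH}{\widetilde{H}}
\newcommand{\hOm}{\widehat{\Omega}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

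\title[Supersingular Eisenstein classes]{Supersingular Eisenstein classes and the $p$-adic Jacquet--Langlands transfer of Bianchi cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The coherent Eisenstein classes of an abelian scheme acquire additional symmetries at a prime of supersingular reduction. We use these to construct a $p$-adic Jacquet--Langlands transfer over an imaginary quadratic field in which $p$ splits. The Hecke eigenvalues of every cohomological Bianchi cusp form are shown to occur, at the same tame level and with no local hypothesis at $p$, in the completed cohomology of the quaternion algebra ramified at the two primes above $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with Eisenstein classes on deformations of supersingular abelian varieties. Kings and Sprang \cite{ks} have attached classes in the cohomology of a group $\Delta$ in degree $d-1$ to an abelian scheme of relative dimension $d$ on which $\Delta$ acts. They are coherent counterparts of the topological classes of Beilinson, Kings and Levin \cite{bkl}. We apply this construction to the square of a supersingular abelian surface with multiplication by an imaginary quadratic field $K$. Both $\GL_2(K)$ and the unit group of a quaternion algebra $D$ over $K$ act on this fourfold by quasi-isogenies. The second action does not lift to characteristic zero, but a large subgroup acts on the universal deformation. The outcome is a class in degree $3$, with $p$-adic coefficients, on the product of two arithmetic hyperbolic $3$-manifolds.

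A class on a product can serve as the kernel of a correspondence, and the one obtained here is of Jacquet--Langlands type. The classical correspondence \cite{jl} transfers a cusp form to a quaternion algebra only if the form is a discrete series at each ramified place. Serre \cite{serre} discovered that over $\bQ$ the condition at $p$ disappears modulo $p$. Whether this persists over an imaginary quadratic field is a natural question, but the known methods give no access to it. There is no Shimura variety, and there is no known supply of congruent forms in characteristic zero. We answer the question affirmatively for all cohomological cusp forms, both modulo $p$ and $p$-adically.

To state the result, let $K\subseteq\bC$ be an imaginary quadratic field and let $p=\fp\bar\fp$ be a prime that splits in $K$. We fix an isomorphism $\bC_p\cong\bC$. Let $D$ be the quaternion algebra over $K$ ramified exactly at $\fp$ and $\bar\fp$. We write $\bA$ for the ring of finite adeles of $K$ away from $p$ and identify $D\otimes_K\bA$ with $M_2(\bA)$. Fix a finite set $\Sigma$ of primes not dividing $p$ and a compact open subgroup
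\[
U^p\,=\,U_\Sigma\times\prod_{v\notin\Sigma,\,v\nmid p}\GL_2(\cO_v)\,\subseteq\,\GL_2(\bA).
\]
Let $\bT=\bZ[T_v,S_v^{\pm1}\mid v\notin\Sigma,\ v\nmid p]$ be the spherical Hecke algebra, where $T_v$ and $S_v$ are the double cosets of $\mat{\varpi_v}001$ and $\mat{\varpi_v}00{\varpi_v}$. For small compact open subgroups $U'_p$ of $D_p^*=(D\otimes\bQ_p)^*$ the quotients
\[
X^D_{U^pU'_p}\,=\,D^*\backslash\left(\bH^3\times\GL_2(\bA)/U^p\times D_p^*/U'_p\right)
\]
are closed hyperbolic $3$-manifolds. For a finite extension $E/\bQ_p$ the algebra $\bT$ acts on the completed cohomology \cite{emerton}
\[
\wH^1_D(U^p,\cO_E)\,=\,\varprojlim_n\,\varinjlim_{U'_p}\,H^1(X^D_{U^pU'_p},\cO_E/p^n).
\]

A cuspidal automorphic representation $\pi$ of $\GL_2(\bA_K)$ is called {\it cohomological} if it contributes to the cohomology of the Bianchi manifolds with coefficients in an algebraic representation of $\mathrm{Res}_{K/\bQ}\GL_2$. Up to twists these correspond to the Bianchi newforms of weight $\ge2$. If $\pi^{U^p}\ne0$ then $\bT$ acts on this space by a character $\lambda$ with values in a number field. We choose $E$ so that it contains these values.

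\begin{theorem}
\label{theorem:main}
Let $\pi$ be a cohomological cuspidal automorphic representation of $\GL_2(\bA_K)$ with $\pi^{U^p}\ne0$. Then there is a non-zero class $c\in\wH^1_D(U^p,\cO_E)$ such that $Tc=\lambda(T)c$ for all $T\in\bT$.
\end{theorem}

\begin{coro}
\label{coro:modp}
For some $U'_p$ the reduction of $\lambda$ is the system of eigenvalues of a non-zero class in $H^1(X^D_{U^pU'_p},\overline{\bF}_p)$.
\end{coro}

\begin{remarks}
(a) Nothing is assumed about $\pi_\fp$, $\pi_{\bar\fp}$ or the residual Galois representation, and $p=2$ is allowed. If both local components are discrete series then $\pi$ has a classical transfer. If one of them is a principal series, which for given $\pi$ is the case for almost all $p$, then no automorphic form on $D^*$ has the eigenvalues $\lambda$.
\medskip

\noi (b) Over $\bQ$ the analogue of Cor.\ \ref{coro:modp} is one half of Serre's theorem. Howe \cite{howe} lifted that theorem to an isomorphism of completed Hecke algebras, and Fam and Ghitza \cite{fg} study its quaternionic variants. A $p$-adic Jacquet--Langlands functor, compatible with the cohomology of Shimura curves, is due to Scholze \cite{scholze}. From Serre we borrow the idea that the quaternion algebra should appear through the quasi-isogenies of a supersingular object. Over imaginary quadratic fields Calegari and Venkatesh \cite{cv} proposed a Jacquet--Langlands correspondence for torsion classes and compared the orders of the homology groups on the two sides. Such a comparison does not identify Hecke eigenvalues. For a general $\pi$ that is a principal series at a prime above $p$ we know of no earlier proof even of Cor.\ \ref{coro:modp}.
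\medskip

\noi (c) The theorem applies to the representation attached to a modular elliptic curve over $K$ without complex multiplication. Modularity has been proved for many $K$ by Caraiani and Newton \cite{cn}, and a proof in general is announced in \cite{oai}. We do not use these results.
\medskip

\noi (d) We do not transfer mod $p$ eigenclasses of Bianchi groups that have no lift to characteristic zero. Nor do we prove a transfer in the opposite direction.
\end{remarks}

The proof runs as follows. In section \ref{section:eis} we construct the coherent Eisenstein class on the tower of all prime-to-$p$ isogenies. This makes it equivariant for rational, and not only integral, matrices. The corresponding adelic refinement of the topological classes is due to Galanakis and Spie{\ss} \cite{gs}. In section \ref{section:ss} we contract the supersingular Eisenstein class with a cusp form and obtain a Hecke eigenclass for $D^*$. (For Eisenstein classes as theta kernels in characteristic zero see \cite{bcg1, bcg2}.)

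The difficulty is to show that this eigenclass is not zero. We evaluate it on elements $\gamma\in D^*$ that lift to automorphisms of an abelian surface in characteristic zero. Such a value can be computed over $\bC$. In section \ref{section:periods} we find that it is an $L$-value of $\pi$ times the integral of a vector in $\pi$ over a closed geodesic with rational trace. The vector does not lie in the minimal $\SU(2)$-type, so the integral is not a homological invariant. In section \ref{section:proof} we let the geodesic degenerate to a path between two cusps and apply a non-vanishing theorem of Rohrlich.

\paragraph{Notation} We denote by $\bA_K$ and $\bA_f$ the adeles and the finite adeles of $K$, by $d_K$ its discriminant and by $\Norm(v)$ the norm of a prime $v$. We put $|z|_\bC=z\bar z$, and $|\cdot|_K$ is the idele norm. The locally constant functions $X\to M$ with compact support are denoted by $C_c(X,M)$. Throughout, $\cO\subseteq\bC_p\cong\bC$ is the ring of integers of a sufficiently large finite extension of $W(\overline{\bF}_p)[1/p]$ containing $E$. We use the matrices
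\[
n(b)=\mat1b01,\quad\bar n(b)=\mat10b1,\quad a_t=\mat{e^{t/2}}00{e^{-t/2}},\quad r_\theta=\mat{e^{i\theta/2}}00{e^{-i\theta/2}},\quad w=\mat0{-1}10.
\]
The symbol $\doteq$ means equality up to a non-zero constant.

\section{Hecke operators and completed cohomology}
\label{section:hecke}

\paragraph{Cohomology with level structure} Let $H$ be a locally profinite group, $U$ a compact open subgroup, $\Delta\to H$ a homomorphism and $M$ an $\cO_E[\Delta]$-module. We let $\Delta$ act on $\Maps(H/U,M)$ by $(\delta f)(h)=\delta f(\delta^{-1}h)$ and put
\[
\cH^i(\Delta,U;M)\,=\,H^i(\Delta,\Maps(H/U,M)).
\]
A double coset $T=UhU=\bigsqcup h_iU$ acts by $(Tf)(x)=\sum f(xh_i)$. We write $T^\vee=Uh^{-1}U$. If $\cS$ is an $H$-module and $\Phi\in\cS^U$, then the $\Delta$-equivariant map $\Hom(\cS,M)\to\Maps(H/U,M)$, $f\mapsto(h\mapsto f(h\Phi))$, induces a map
\begin{equation}
\label{frob}
H^i(\Delta,\Hom(\cS,M))\lra\cH^i(\Delta,U;M),\quad\theta\mapsto\theta_\Phi,\qquad\mbox{with}\quad T\theta_\Phi=\theta_{T\Phi}.
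\end{equation}

We need one example. Let $\mu$ be a ray class character of $K$ that is unramified at $\Sigma$ and at $p$. The group $\GL_2(\bA)\times\GL_2(\bA)$ acts on $C_c(M_2(\bA),\cO)$ by
\begin{equation}
\label{action}
((g,h)\Phi)(x)\,=\,\mu(\det(g^{-1}h))\,\Phi(g^{-1}xh).
\end{equation}

\begin{lemma}
\label{lemma:hecke}
If $\Phi$ is fixed by $U^p\times U^p$ then $(1\otimes T)\Phi=(T^\vee\otimes1)\Phi$ for all $T\in\bT$.
\end{lemma}

\begin{proof} We may assume that $T$ is a double coset at one prime $v$. Both sides are locally constant, so it suffices to compare them at points $x$ with $x_v$ invertible. Fix the other components of $x$. Then $f(x_v)=\mu(\det x_v)\Phi(x)$ is a function on $\GL_2(K_v)$ that is bi-invariant under $\GL_2(\cO_v)$. The assertion becomes $\int_Tf(x_vh)\,dh=\int_Tf(hx_v)\,dh$. This holds because the spherical Hecke algebra is commutative.
\end{proof}

\paragraph{A criterion for the existence of eigenvectors} Let $U'_p\subseteq D_p^*$ be a torsion-free open pro-$p$ subgroup and put $\Gamma'=D^*\cap U'_p$. It maps to $\GL_2(\bA)$. Suppose that $\gamma\in\Gamma'\setminus\{1\}$ fixes a coset $hU^p$. If $\ell:M\to N$ is a $\gamma$-invariant linear map, then restriction to $\gamma^{\bZ}$, evaluation at $h$ and $\ell$ define a homomorphism
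\[
P_\ell:\cH^1(\Gamma',U^p;M)\lra H^1(\gamma^{\bZ},N)=N.
\]

\begin{prop}
\label{prop:criterion}
Let $(M_n)$ be an inverse system of smooth $\cO_E[U'_p]$-modules with compatible $\gamma$-invariant linear maps $\ell_n:M_n\to\cO/p^n$. Let $c_n\in\cH^1(\Gamma',U^p;M_n)$ be compatible classes with $Tc_n=\lambda(T)c_n$ for all $T\in\bT$. If $P=\varprojlim P_{\ell_n}(c_n)\in\cO$ is non-zero, then the conclusion of Thm.\ \ref{theorem:main} holds.
\end{prop}

\begin{proof} There is an $\cO_E$-linear map $\cO\to\cO_E$ that does not kill $P$. So we may replace $\cO$ by $\cO_E$. Let $\cC_n=C_c(U'_p,\cO_E/p^n)$, with $U'_p$ acting by right translations. By weak approximation and Shapiro's Lemma
\[
\cH^i(\Gamma',U^p;\cC_n)\,=\,\varinjlim_{U''_p}H^i(X^D_{U^pU''_p},\cO_E/p^n).
\]
The closure of $\gamma^{\bZ}$ is isomorphic to $\bZ_p$ and acts freely on $U'_p$ from the left. Hence $f\mapsto f(\gamma\,\cdot)-f$ is surjective on $\cC_n$, and we have an exact sequence of $U'_p$-modules
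\begin{equation}
\label{diffseq}
0\lra\cC_n^\gamma\lra\cC_n\lra\cC_n\lra0.
\end{equation}
The map $m\mapsto(u\mapsto\ell_n(um))$ is an equivariant homomorphism $M_n\to\cC_n^\gamma$, and $\ell_n$ is its composite with the $\gamma$-invariant functional $f\mapsto f(1)$. Let $b_n\in\cH^1(\Gamma',U^p;\cC_n^\gamma)$ be the image of $c_n$. The images of the $b_n$ in $\cH^1(\Gamma',U^p;\cC_n)$ form an element $c\in\wH^1_D(U^p,\cO_E)$ with $Tc=\lambda(T)c$.

Assume that $c=0$. By \eqref{diffseq} each $b_n$ then comes from $\cH^0(\Gamma',U^p;\cC_n)$. By strong approximation this group consists of functions that factor through the reduced norm. It is therefore killed by $T=T_v^2-(\Norm(v)+1)^2S_v$, and we get $\lambda(T)P=0$. But $\lambda(T)=0$ would mean that the Satake parameters of $\pi_v$ have ratio $\Norm(v)^{\pm1}$. This is impossible since $\pi_v$ is infinite-dimensional.
\end{proof}

\section{Adelic Eisenstein classes in coherent cohomology}
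\label{section:eis}

\paragraph{The construction} Let $R$ be either $\cO$ or an Artinian local $\cO$-algebra with residue field $\overline{\bF}_p$. Let $Y$ be an abelian scheme over $R$ of relative dimension $d\ge2$, and let $V$ be its rational Tate module away from $p$. For each compact open subgroup $\Lambda\subseteq V$ there is an abelian scheme $Y_\Lambda$ with a prime-to-$p$ quasi-isogeny to $Y$ that identifies its Tate module with $\Lambda$. The $Y_\Lambda$ form an inverse system with \'etale transition maps. The group of torsion sections of $Y_\Lambda$ of order prime to $p$ is $V/\Lambda$, so $V$ acts on the system by translations.

Suppose that a group $\Delta$ acts $\cO$-linearly on $R$ and compatibly on $Y$ by prime-to-$p$ quasi-isogenies. Thus each $\delta\in\Delta$ gives isomorphisms $Y_\Lambda\to Y_{\delta\Lambda}$ that cover its action on the base. Let $\Omega$ be the sheaf of relative $d$-forms and let $\hOm$ be its completion at the closed point $o$ of the zero section. This completion does not depend on $\Lambda$ and is a $\Delta$-module. Put
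\[
\cS\,=\,\Big\{\Phi\in C_c(V,\cO)\ \Big|\ \Phi(0)=0,\ \int_V\Phi=0\Big\}.
\]
It is a free $\cO$-module, being a submodule of the free module $C_c(V,\cO)$.

For a smooth $\cO[V]$-module $N$ let $N(V)$ be the kernel of the projection onto the coinvariants $N_V$. It is the union of the kernels of the operators that average over a subgroup $\Lambda$. These operators exist because $\Lambda$ has pro-order prime to $p$. Hence $N\mapsto N(V)$ and $N\mapsto N_V$ are exact functors.

Let $C$ be the direct limit over $\Lambda$ of the complexes of global sections of the Godement resolution of $\Omega$ on $Y_\Lambda$. It is a complex of smooth $V$-modules with a compatible action of $\Delta$. Let $C_\tor\subseteq C$ consist of the cochains that are supported, at some level $\Lambda$, on a finite subset of $V/\Lambda$. Let $C'_\tor\subseteq C_\tor$ be defined by requiring in addition that this subset does not contain $0$. We put
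\[
B=C'_\tor\cap C(V)\qquad\mbox{and}\qquad Q=C(V)/B.
\]

The zero section is locally cut out by a regular sequence $t_1,\ldots,t_d$. So the cohomology of $\Omega$ with support in it is concentrated in degree $d$. We call this module $J$. It contains the fundamental class $[0]$, the class of $dt_1\cdots dt_d/(t_1\cdots t_d)$, which is independent of the coordinates.

\begin{lemma}
\label{lemma:q}
We have $H^i(Q)=0$ for $i<d-1$, and
\[
H^{d-1}(Q)\,=\,\Big\{f\in C_c(V\setminus\{0\},J)\ \Big|\ \int_Vf=0\Big\}.
\]
\end{lemma}

\begin{proof} Translations act trivially on $H^i(Y_\Lambda,\Omega)$. Hence $C(V)$ is acyclic and $H^i(Q)=H^{i+1}(B)$. The cohomology of $C_\tor$, $C'_\tor$ and $(C_\tor)_V$ is concentrated in degree $d$. There it equals $C_c(V,J)$, $C_c(V\setminus\{0\},J)$ and $J$ respectively, the last identification being given by integration. Every element of $C_\tor$ has a translate in $C'_\tor$, and $C_\tor\cap C(V)=C_\tor(V)$. So the sequence
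\[
0\lra B\lra C'_\tor\lra(C_\tor)_V\lra0
\]
is exact, and the assertion follows.
\end{proof}

As $\cS$ is free, the lemma gives
\[
H^{d-1}(\Delta,\Hom(\cS,Q))\,=\,\Hom_\Delta(\cS,H^{d-1}(Q)).
\]
The right side contains the map $\Phi\mapsto\Phi\cdot[0]$. The cochains in $B$ have germ zero at $o$. Taking germs therefore maps $Q$ to a resolution of the direct limit of the stalks $\Omega_{Y_\Lambda,o}$, and this limit maps to $\hOm$.

\begin{df}
\label{df:eis}
The adelic Eisenstein class $\Eis_Y\in H^{d-1}(\Delta,\Hom(\cS,\hOm))$ is the image of the map $\Phi\mapsto\Phi\cdot[0]$.
\end{df}

Godement resolutions and fundamental classes are functorial. Hence $\Eis_Y$ is compatible with restriction to subgroups of $\Delta$ and with equivariant base change $R\to R'$.

\paragraph{Complex realization} Now let $R=\cO$. Write $Y(\bC)=\ft/L$ and $L_\bQ=L\otimes\bQ$. Let $\Phi_p$ be a $\bZ$-valued function with finite support on $Y[p^\infty]=(L\otimes\bQ_p)/(L\otimes\bZ_p)$, such that $\Phi_p(0)=0$. We assume that the points of the support are defined over $\cO$ and reduce to $o$. An element of $\Sym^j\ft$ is an invariant differential operator. So for $j\ge0$ we can define
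\begin{equation}
\label{ev}
\ev_j:\hOm\lra(\Sym^j\ft\otimes\det\ft)^\vee,\qquad\ev_j(\eta)(\partial\otimes\nu)=\sum_y\Phi_p(y)\,(\partial\langle\eta,\nu\rangle)(-y).
\end{equation}

Let $\fh$ be the cone of positive definite Hermitian forms $q$ on $\ft$, linear in the first variable. For $z\in\ft$ put $u=q(\cdot,z)\in\ft^\vee$, and let $u_1,\ldots,u_d$ be its coordinates. For fixed $z$ we regard $u$ as a function of $q$ and put
\[
\kappa_j(z)\,=\,u^j\,e^{-q(z,z)}\,du_1\wedge\ldots\wedge du_d.
\]
This is a $d$-form on $\fh$ with values in $(\Sym^j\ft\otimes\det\ft)^\vee$, and its formation commutes with $\GL(\ft)$. The next result is a variant of the analytic formulas in \cite{ks} and \cite{bcg2}.

\begin{prop}
\label{prop:analytic}
Let $\Phi\in\cS$ and let $\Delta_1\subseteq\Delta$ be a subgroup that stabilizes $\Phi$, $\Phi_p$ and some $\Lambda$. Suppose that $\Delta_1$ acts freely and properly on a contractible submanifold $\cP\subseteq\fh/\bR_+$. Then, up to a non-zero constant depending only on $d$ and $j$, the class $\ev_j(\Eis_Y(\Phi))$ in the cohomology of $\Delta_1$ is represented by the following $(d-1)$-form on $\cP$:
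\begin{equation}
\label{thetaform}
\int_{\bR_+}\ \sum_{\xi\in L_\bQ}\Phi(\xi)\,\Phi_p(\xi)\,\kappa_j(\xi).
\end{equation}
The integral is taken along the fibres of $\fh\to\fh/\bR_+$.
\end{prop}

\begin{proof} Define $C^\an$ and $C^\an_\tor$ as above for the complex manifolds $Y_\Lambda(\bC)$, and put $Q^\an=(C^\an/C^\an_\tor)(V)$. As in Lemma \ref{lemma:q}, the complex $Q^\an$ has no cohomology below degree $d-1$, and $H^{d-1}(Q^\an)$ injects into $H^d(C^\an_\tor)$. So a class in $H^{d-1}(\Delta_1,Q^\an)$ is determined by its image in $H^d(C^\an_\tor)$, which we call its residue. The germ at a non-zero $p$-power torsion point is defined on $Q^\an$, compatibly with the map $Q\to Q^\an$. Hence $\ev_j(\Eis_Y(\Phi))$ can be computed from any class in $H^{d-1}(\Delta_1,Q^\an)$ with residue $\Phi\cdot[0]$.

Choose $\Delta_1$-stable subgroups $\Lambda\subseteq\Lambda'$ such that $\Phi$ is a function on $Z=\Lambda'/\Lambda\subseteq Y_\Lambda(\bC)$, and let $Y^\circ$ be the complement of $Z$. Consider the smooth $\Omega$-valued forms on $Y^\circ\times\cP$ in the differentials $d\bar z_i$ and those of $\cP$, with the differential $d'=\bar\partial+d_\cP$. They give a fine resolution of the inverse image of $\Omega$. Thus the $\Delta_1$-invariant forms compute the equivariant cohomology of $Y^\circ$ with coefficients in $\Omega$.

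On $\ft\times\fh$ put $\kappa=e^{-q(z,z)}\,d'u_1\wedge\ldots\wedge d'u_d\otimes dz_1\cdots dz_d$. It is $\GL(\ft)$-invariant. It is closed, because $q(z,z)=\sum z_iu_i$ and $d'z_i=0$. Let
\[
\mathcal E\,=\,\int_{\bR_+}\ \sum_{\xi\in L\otimes\bZ_{(p)}}\Phi(\xi)\,\kappa(z-\xi).
\]
Along a ray $tq$ the sum decays exponentially for $t\to\infty$, provided that $z$ stays away from $Z$. It also does so for $t\to0$, by Poisson summation and $\int\Phi=0$. So $\mathcal E$ is a closed invariant $(d-1)$-form on $Y^\circ\times\cP$. Its average over the translations by $Z$ is zero, hence it defines a class in $H^{d-1}(\Delta_1,Q^\an)$.

Near a point $\xi$ the form $\mathcal E$ differs from $\Phi(\xi)\int_{\bR_+}\kappa(z-\xi)$ by a smooth closed form. For fixed $q$ and in orthonormal coordinates we have
\[
\int_{\bR_+}\kappa\,\doteq\,\|z\|^{-2d}\sum_i(-1)^i\,\bar z_i\,d\bar z_1\cdots\widehat{d\bar z_i}\cdots d\bar z_d\otimes dz_1\cdots dz_d.
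\]
This is the Bochner--Martinelli kernel, which represents a non-zero multiple of $[0]$ (\cite{gh}, Ch.\ 5, \S1). So the residue of $\mathcal E$ is a fixed non-zero multiple of $\Phi\cdot[0]$. Finally, $\partial/\partial z_i$ multiplies $\kappa$ by $-u_i$. Applying \eqref{ev} to $\mathcal E$ therefore gives \eqref{thetaform} up to sign.
\end{proof}

\section{Supersingular Eisenstein classes}
\label{section:ss}

\paragraph{Normalization of $\pi$} Let $W_1$ and $W_2$ be the standard representations of $\GL_2(\cO_K\otimes\bZ_p)$ on $\cO^2$ given by the two embeddings of $K$. For $k\ge0$ put
\[
\cW\,=\,(\Sym^kW_1\otimes\det W_1)\otimes(\Sym^kW_2\otimes\det W_2).
\]
An irreducible coefficient system with cuspidal cohomology differs from some $\cW_\bC$ by an algebraic character of the determinant \cite{harder}. There are algebraic Hecke characters of $K$ of any infinity type that are unramified outside $p$. Multiplication by the $p$-adic avatar of such a character, composed with the reduced norm, is an automorphism of $\wH^1_D(U^p,\cO_E)$ that twists the eigenvalues accordingly. Enlarging $E$ does not affect Thm.\ \ref{theorem:main}. So we may and will assume that $\pi$ contributes to the cohomology with coefficients in $\cW_\bC$.

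Choose a torsion-free open subgroup $U_p\subseteq\GL_2(\cO_K\otimes\bZ_p)$ such that $\pi$ has non-zero invariants under $U=U^pU_p$. Put $\Gamma=\GL_2(K)\cap U_p$ and
\[
X_U\,=\,\GL_2(K)\backslash(\bH^3\times\GL_2(\bA_f)/U)\,=\,\Gamma\backslash(\bH^3\times\GL_2(\bA)/U^p).
\]
Since $\bT$ acts on the finitely generated $\cO$-module $H^1(X_U,\cW)$, the values of $\lambda$ lie in $\cO_E$.

\paragraph{The kernel} Let $A$ be an abelian surface over $\cO$ with an action of $\cO_K$ and with supersingular special fibre $A_0$. Then $\End(A_0)\otimes\bQ$ is the algebra of $2\times2$-matrices over the rational quaternion algebra ramified at $p$ and $\infty$. The centralizer of $K$ in it is the base change of that quaternion algebra to $K$. We identify the opposite of this centralizer with $D$, and let $\delta\in D^*$ act on $A_0$ by the quasi-isogeny $\delta^{-1}$.

We choose an isomorphism of the rational Tate module of $A$ away from $p$ with the row vectors $\bA^2$. It yields an isomorphism $D\otimes_K\bA\cong M_2(\bA)$. Any two such isomorphisms are conjugate, so we may take it to be the one fixed in the introduction. For $Y=A\times A$ we then have $V=M_2(\bA)$, and $(g,\delta)\in\GL_2(K)\times D^*$ acts by $x\mapsto gx\delta^{-1}$.

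The $p$-divisible group of $A_0$ is the product of $A_0[\fp^\infty]$ and $A_0[\bar\fp^\infty]$. Both are formal groups of dimension $1$ and height $2$. By the theorems of Serre--Tate (\cite{katz}, Thm.\ 1.2.1) and Lubin--Tate \cite{lt}, the deformations of $A_0$ with its $\cO_K$-action are pro-represented by a power series ring $R$ in two variables over $\cO$. The lift $A$ corresponds to a homomorphism $R\to\cO$. Let $\cA$ be the universal deformation and $\cY=\cA\times\cA$. Let $e$ be the ramification index of $\cO$, let $\fm$ be the maximal ideal of $R$, and let $\cY_n$ be the abelian scheme over $R/\fm^{en}$ given by $\cY$.

Choose $U'_p$ as in section \ref{section:hecke} and small enough to act on $A_0[p^\infty]$ by automorphisms. It then acts on $R$. By the Serre--Tate theorem $\Gamma\times\Gamma'$ acts on $\cY_n$ by prime-to-$p$ quasi-isogenies that cover this action. So Def.\ \ref{df:eis} gives compatible classes
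\[
\Eis_{\cY_n}\in H^3(\Gamma\times\Gamma',\Hom(\cS,\hOm)).
\]
The character $\mu$ is trivial on the image in $\bA^*$ of any element of $K^*$ that is a unit at $p$. Hence the action of $\Gamma\times\Gamma'$ on $\cS$ is the restriction of \eqref{action}.

We pass to a smaller module of coefficients. Write $\Lie\cA=\cL_1\oplus\cL_2$ according to the action of $\cO_K$, so that $\Lie\cY=W_1\otimes\cL_1\oplus W_2\otimes\cL_2$. Put $\cL=(\cL_1\otimes\cL_2)^{k+2}$. Then
\begin{equation}
\label{summand}
\cW\otimes\cL\,\subseteq\,\Sym^{2k}(\Lie\cY)\otimes\det(\Lie\cY).
\end{equation}
Let $(\widehat R,\fn)$ be the completed local ring of $\cY$ at $o$, and let $M_n$ be the module of $\Gamma$-coinvariants of $\cL^\vee\otimes_R\widehat R/\fn^{en}$. It is a smooth $U'_p$-module. Indeed, by Drinfeld's rigidity lemma (\cite{katz}, Lemma 1.1.3) an automorphism that is congruent to $1$ modulo a high power of $p$ lifts to a given Artinian deformation, and the lift is trivial on a given infinitesimal neighbourhood of the origin.

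Applying the differential operators in \eqref{summand} to a $4$-form defines a $\Gamma\times\Gamma'$-equivariant map $\hOm\to\cW^\vee\otimes M_n$. Fix $\Phi\in\cS$ invariant under $U^p\times U^p$. By \eqref{frob} we obtain from $\Eis_{\cY_n}$ the {\it supersingular Eisenstein classes}
\[
\Theta_n\,\in\,\cH^3(\Gamma\times\Gamma',U^p\times U^p;\cW^\vee\otimes M_n).
\]
By Poincar\'e duality $H^1_c(X_U,\cW)=H_2(X_U,\cW)=H_2(\Gamma,\cO[\GL_2(\bA)/U^p]\otimes\cW)$. The slant product with $\Theta_n$ is therefore a homomorphism
\begin{equation}
\label{transfer}
H^1_c(X_U,\cW)\lra\cH^1(\Gamma',U^p;M_n).
\end{equation}

\begin{lemma}
\label{lemma:equivariant}
The map \eqref{transfer} is $\bT$-linear.
\end{lemma}

\begin{proof} By \eqref{frob} and Lemma \ref{lemma:hecke} we have $(1\otimes T)\Theta_n=(T^\vee\otimes1)\Theta_n$. The operator $T^\vee$ is adjoint to $T$ for the Poincar\'e pairing.
\end{proof}

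\paragraph{Restriction to liftable automorphisms} Suppose that we are given $h\in\GL_2(\bA)$, a $U_p$-invariant function $\Phi_p$ on $Y[p^\infty]$ as in \eqref{ev}, and an element $\gamma\in D^*$ of infinite order such that
\medskip

\noi (i) $\gamma$ lifts to an automorphism of $A$ with determinant $1$ on $\Lie A$;

\noi (ii) $\gamma$ fixes $hU^p$ and $\Phi_p$.
\medskip

\noi Note that all $p$-power torsion points of $Y$ reduce to $o$, as $A_0$ is supersingular. The group $\Gamma\times\gamma^\bZ$ acts on the abelian scheme $Y$ over $\cO$. Choose a basis of $\cL\otimes_R\cO$. By \eqref{summand} the map $\ev_{2k}$ then gives an equivariant map $\ev:\hOm\to\cW^\vee$. We apply to $\Eis_Y$ the homomorphism
\[
\Hom(\cS,\hOm)\lra\Maps(\GL_2(\bA)/U^p,\cW^\vee),\qquad f\mapsto\big(g\mapsto\ev(f((g,h)\Phi))\big).
\]
This gives a class in $H^3(X_U\times S^1,\cW^\vee)$, where $S^1$ is the classifying space of $\gamma^\bZ$. Its integral over $S^1$ will be denoted by
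\[
\Eis(\gamma)\,\in\,H^2(X_U,\cW^\vee).
\]

\begin{prop}
\label{prop:reduction}
Suppose that $\Eis(\gamma)$ pairs non-trivially with a class $z\in H^1_c(X_U,\cW_\bC)$ on which $\bT$ acts by $\lambda$. Then the conclusion of Thm.\ \ref{theorem:main} holds.
\end{prop}

\begin{proof} We have $\Eis(\gamma^m)=m\Eis(\gamma)$, so we may assume that $\gamma\in\Gamma'$. The $\lambda$-eigenspace is defined over the fraction field of $\cO$, and the torsion of $H^1_c(X_U,\cW)$ has bounded exponent. So we may also assume that $z$ is a $\lambda$-eigenvector in $H^1_c(X_U,\cW)$. Let $c_n$ be its image under \eqref{transfer}. By Lemma \ref{lemma:equivariant} the $c_n$ are compatible $\lambda$-eigenvectors.

Specializing along $R\to\cO$ and applying $f\mapsto\sum_y\Phi_p(y)f(-y)$ gives a $\Gamma$-invariant functional $\cL^\vee\otimes\widehat R\to\cO$. It maps $\cL^\vee\otimes\fn^{en}$ into $p^n\cO$, so it induces maps $\ell_n:M_n\to\cO/p^n$. These are $\gamma$-invariant by (i) and (ii). On $\Gamma\times\gamma^\bZ$ both $\Eis_{\cY_n}$ and $\Eis_Y$ specialize to the Eisenstein class of $Y\otimes\cO/p^n$. Hence $P_{\ell_n}(c_n)$ is, up to a fixed sign, the reduction modulo $p^n$ of the pairing of $z$ with $\Eis(\gamma)$. Now apply Prop.\ \ref{prop:criterion}.
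\end{proof}

\section{Eisenstein classes and periods of cusp forms}
\label{section:periods}

From now on we work over $\bC$. We recall some standard facts (see \cite{harder} and \cite{hida}, \S\S2, 3, 6). We have $\pi=\pi_0\otimes|\det|_K^{-(k+2)/2}$ with $\pi_0$ unitary. The archimedean component of $\pi_0$ is unitarily induced from the two characters $(z/|z|)^{\pm(k+1)}$, taken in either order. Its $\SU(2)$-types are $\Sym^{2j}\bC^2$ for $j\ge k+1$, each with multiplicity one. The Whittaker function of an extreme weight vector of the minimal type is given on $\mat t001$, $t>0$, by a non-zero multiple of $t^{k+2}K_{k+1}(4\pi t)$, where $K_{k+1}$ is the Bessel function.

Fix a non-zero $U$-invariant vector in the finite part of $\pi$. It determines an $\SU(2)$-equivariant embedding $\Sym^{2k+2}\bC^2\to\pi$, $P\mapsto\varphi[P]$. This embedding defines a closed, rapidly decreasing $1$-form $\omega$ on $X_U$ with values in $\cW_\bC$. By \cite{borel} the form $\omega$ has a class $z\in H^1_c(X_U,\cW_\bC)$, whose pairing with the class of a closed form of moderate growth is given by integration. The algebra $\bT$ acts on $z$ by $\lambda$.

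We will use the following theorem twice.

\begin{theorem}[Rohrlich \cite{rohrlich}]
\label{theorem:rohrlich}
Let $\sigma$ be a cuspidal automorphic representation of $\GL_2$ over a number field, let $s_0\in\bC$ and let $S$ be a finite set of primes. There is a ray class character $\chi$, unramified at $S$, such that the complete $L$-function $L(s,\sigma\otimes\chi)$ does not vanish at $s_0$.
\end{theorem}

If $\sigma$ is unitary and $\Real(s_0)\ge1/2$ then all local factors are finite at $s_0$. So the non-vanishing persists when finitely many of them are removed.

\paragraph{A Godement--Jacquet integral} Let $e_1,e_2$ be the standard basis of $\bC^2$. For a column vector $x$ put $x^\dagger=(-\bar x_2,\bar x_1)^t$, and let $x^*$ be its conjugate transpose. The map $x\mapsto x^\dagger$ commutes with $\SU(2)$. For a matrix $v\in M_2(\bC)$ with columns $x,y$ we define elements of $\Sym^{2k+2}\bC^2$ by
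\[
\Psi_0(v)=e^{-|x|^2-|y|^2}\,(x^\dagger)^{k+1}y^{k+1},\qquad\Psi(v)=(x^*y)\,\Psi_0(v).
\]
Let $X$ be the element of the complexified Lie algebra of $\SL_2(\bC)$ that acts on functions by $(Xf)(v)=\frac{\partial}{\partial\bar b}f(v\,n(b))|_{b=0}$. The columns of $v\,n(b)$ are $x$ and $y+bx$. Hence
\begin{equation}
\label{raising}
\Psi=-X\Psi_0,\qquad\Psi_0(vr_\theta)=e^{-i(k+1)\theta}\Psi_0(v),\qquad\Psi(vr_\theta)=e^{-i(k+2)\theta}\Psi(v).
\end{equation}
For $\mu$ and $\Phi$ as in section \ref{section:ss} put $\Phi_f=\Phi\otimes1_{U_p}$, a function on $M_2(\bA_f)$. For $h\in\SL_2(\bC)\times\GL_2(\bA_f)$ define
\begin{equation}
\label{lift}
F(h)=\int_{\GL_2(K)\backslash\GL_2(\bA_K)}\ \sum_{\xi\in M_2(K)}\mu(\det(g^{-1}h))\,\Phi_f(g_f^{-1}\xi h_f)\,\varphi[\Psi(g_\infty^{-1}\xi h_\infty)](g)\,dg.
\end{equation}

\begin{lemma}
\label{lemma:gj}
The integral \eqref{lift} converges absolutely. One can choose $\mu$ and a $U^p\times U^p$-invariant $\Phi\in\cS$ such that $F\doteq X\varphi[e_2^{2k+2}]$.
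\end{lemma}

\begin{proof} Let $g$ lie in a Siegel domain, with height $\eta$, and put $\rho=|\det g_\infty|$. The term $\xi=0$ is absent. So the theta series $\sum_\xi\Phi_f\Psi$ in \eqref{lift} is $O((\rho\eta)^N)$ for every large $N$. Since $\int\Phi=0$, Poisson summation shows that it is also $O(\rho^4(\eta/\rho)^N)$. Cusp forms decay rapidly in $\eta$. Hence the integral converges absolutely even after we insert $|\det(g^{-1}h)|_K^s$, and this defines an entire function of $s$.

For $\Real(s)\gg0$ we unfold as in (\cite{gj}, \S13). The stabilizer of a matrix of rank one contains the unipotent radical of a Borel subgroup. So these matrices contribute zero by cuspidality. The invertible matrices contribute
\begin{equation}
\label{unfold}
\int_{\GL_2(\bA_K)}\mu(\det v)\,|\det v|_K^s\,\Phi_f(v_f)\,\varphi[\Psi(v_\infty)](hv^{-1})\,d^\times v.
\end{equation}

We first treat the finite places. By Thm.\ \ref{theorem:rohrlich} we can choose $\mu$, unramified at $\Sigma$ and $p$, with $L(\frac{k+1}2,\pi_0^\vee\otimes\mu)\ne0$. Let $\fq\notin\Sigma$ be a prime that does not divide $p$ or the conductor of $\mu$. We let $\Phi$ be the product of the following functions.
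\begin{itemize}
\item At $\Sigma$ we take $1_{U_\Sigma}$.
\item At a prime $v$ where $\mu$ is ramified we take $\mu(\det)^{-1}1_{\GL_2(\cO_v)}$.
\item At $\fq$ we take a $\bZ$-valued element of the spherical Hecke algebra that has integral zero on $M_2(K_\fq)$ and whose local factor in \eqref{unfold} is non-zero at $s=0$. It exists because these two functionals are multiples of distinct characters of the Hecke algebra, $\pi_\fq$ being infinite-dimensional.
\item At all other primes $v\nmid p$ we take $1_{M_2(\cO_v)}$.
\end{itemize}
The factor at $\fq$ ensures that $\Phi\in\cS$. The primes of the last kind contribute to \eqref{unfold} the partial $L$-function of $\pi_0^\vee\otimes\mu$ at $s+\frac{k+1}2$. The remaining finite primes contribute entire scalar functions that do not vanish at $s=0$.

At the archimedean place let $\varphi_\infty$ be the embedding of the minimal type into $\pi_\infty$, and put
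\[
Z(s,\Psi)=\int_{\GL_2(\bC)}|\det v|_\bC^s\ \pi_\infty(v^{-1})\,\varphi_\infty[\Psi(v)]\,d^\times v.
\]
This expression is equivariant for right translations of $\Psi$ by $\SL_2(\bC)$. So $Z(s,\Psi)=-XZ(s,\Psi_0)$ by \eqref{raising}. The function $\Psi_0$ is a Gaussian times a polynomial of degree $2k+2$. Its right translates by $\SU(2)$ therefore involve only the types $\Sym^j\bC^2$ with $j\le2k+2$. Hence $Z(s,\Psi_0)$ lies in the minimal type, and by \eqref{raising} it equals $c(s)\,\varphi_\infty[e_2^{2k+2}]$ for a scalar $c(s)$.

To compute $c(s)$ we use the induced model of $\pi_\infty$ in which $\varphi_\infty[P](1)$ is the coefficient of $e_2^{2k+2}$ in $P$, and evaluate at $1$. The integrand is left invariant under $\mathrm{U}(2)$. So we may take $v=\mat ab0d$ with $a,d>0$ and the measure $d^{-2}\,db\,d^\times a\,d^\times d$. The coefficient in question is $(ad)^{k+1}$ times the Gaussian, and $\pi_\infty(v^{-1})$ contributes $(d/a)(ad)^{k+2}$. Thus
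\[
c(s)\,\doteq\,\int_0^\infty\!\!\int_0^\infty\!\!\int_\bC e^{-a^2-d^2-|b|^2}(ad)^{2k+2+2s}\,db\,d^\times a\,d^\times d\,\doteq\,\Gamma(k+1+s)^2.
\]
All scalar factors are finite and non-zero at $s=0$, and the lemma follows by analytic continuation.
\end{proof}

We fix $\mu$ and $\Phi$ as in the lemma.

\paragraph{Abelian surfaces attached to closed geodesics} Let $h_f=(h,h_p)\in\GL_2(\bA_f)$, where $h\in\GL_2(\bA)$. We call $\gamma\in\SL_2(\cO_K)\cap h_fUh_f^{-1}$ {\it admissible} if its trace $\tau$ is a rational integer, $\tau>2$, and $\ord_p(\tau^2-4)$ is odd. For such $\gamma$ choose $g_\gamma\in\SL_2(\bC)$ and $l>0$ with $\gamma g_\gamma=g_\gamma a_l$.

Consider the row vectors $\bC^2=K^2\otimes\bR$ as a real vector space. For a row $\xi$ write $\xi g_\gamma=(x_1,y_1)$. We give this space the complex structure for which $x_1$ and $\bar y_1$ are linear coordinates. The scalars in $K$ act complex linearly, through both embeddings. Right multiplication by $\gamma$ is complex linear with eigenvalues $e^{\pm l/2}$. The element $\sqrt{d_K}\,(\gamma-\gamma^{-1})\in M_2(K)$ acts as a purely imaginary scalar with square $d_K(\tau^2-4)$.

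It follows that the complex torus $A=\bC^2/p^m\cO_K^2$ is isogenous to the square of an elliptic curve with complex multiplication by $\bQ(\sqrt{d_K(\tau^2-4)})$. Since $p\nmid d_K$, the prime $p$ ramifies in this field. By Deuring's theorem $A$ extends, for $\cO$ large enough, to an abelian surface over $\cO$ with supersingular reduction. So section \ref{section:ss} applies to $A$.

Put $\Phi_p(x)=1_{U_p}(xh_p)$ and choose $m$ so large that $\Phi_p$ is invariant under translations by $p^mM_2(\cO_K\otimes\bZ_p)$. Then $\Phi_p$ is a function on $Y[p^\infty]$ with $\Phi_p(0)=0$. The automorphism $\gamma$ of $A$ gives an element of $D^*$ that satisfies (i) and (ii). Thus $\Eis(\gamma)$ is defined.

\begin{theorem}
\label{theorem:period}
For admissible $\gamma$ we have
\[
\langle z,\Eis(\gamma)\rangle\,\doteq\,\int_0^lF(g_\gamma a_t,h_f)\,dt.
\]
\end{theorem}

\begin{proof} For $Y=A\times A$ we have $L_\bQ=M_2(K)$ and $\ft=M_2(\bC)$. If $x,y$ are the columns of $\xi g_\gamma$, then $(x,\bar y)$ are complex coordinates on $\ft$. The Hermitian forms
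\begin{equation}
\label{family}
q_{g,t}(\xi,\xi)=\|g^{-1}\xi g_\gamma a_t\|^2,\qquad g\in\GL_2(\bC),\ t\in\bR,
\end{equation}
make up a five-dimensional cone in $\fh$, whose image in $\fh/\bR_+$ is $\cP=\bH^3\times\bR$. We apply Prop.\ \ref{prop:analytic} to each connected component of $X_U$. The resulting form has moderate growth, by the estimates in the proof of Lemma \ref{lemma:gj}. We obtain
\begin{equation}
\label{pairing}
\langle z,\Eis(\gamma)\rangle\,\doteq\,\int_{X_U\times\bR_+\times\bR/l\bZ}\omega\wedge\sum_{\xi\in M_2(K)}((g^p,h)\Phi)(\xi)\,\Phi_p(\xi)\,\kappa_{2k}(\xi).
\end{equation}
Here $g^p\in\GL_2(\bA)$ is the adelic coordinate on $X_U$, and $\kappa_{2k}$ is projected to $\cW_\bC^\vee$.

We compute the $5$-form $\omega\wedge\kappa_{2k}(\xi)$ at the point $q_{1,0}$. Write the forms \eqref{family} as $t_1\,x^*Hx+t_2\,y^*Hy$, with $H$ positive Hermitian of determinant $1$. Then $u=(t_1x^*H,\ t_2Hy)$. At $H=1$ we have $dH=\mat\alpha\beta{\bar\beta}{-\alpha}$, where $\alpha,\beta,\bar\beta$ is a basis of the complexified cotangent space of $\bH^3$. The coefficient of $dt_1$ in $du_1\wedge du_2$ is
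\[
\bar x_1^2\,\beta-2\,\bar x_1\bar x_2\,\alpha-\bar x_2^2\,\bar\beta.
\]
Under an $\SU(2)$-isomorphism of the cotangent space with $\Sym^2\bC^2$ this becomes a non-zero multiple of $(x^\dagger)^2$. In the same way the coefficient of $dt_2$ in $du_3\wedge du_4$ becomes a non-zero multiple of $y^2$.

The form $\omega$ involves neither $dt_1$ nor $dt_2$. So only the product of these two terms contributes. Under $\bigwedge^2\Sym^2\bC^2\cong\Sym^2\bC^2$ we have
\[
(x^\dagger)^2\wedge y^2\,\doteq\,\det(x^\dagger,y)\,x^\dagger y\,=\,-(x^*y)\,x^\dagger y.
\]
The projection of $u^{2k}$ to $\cW^\vee_\bC\cong\Sym^k\bC^2\otimes\Sym^k\bC^2$ is a non-zero multiple of $(x^\dagger)^k\otimes y^k$. The wedge product with $\omega$ is given by a non-zero $\SU(2)$-equivariant map
\[
\Sym^2\bC^2\otimes\Sym^k\bC^2\otimes\Sym^k\bC^2\lra\pi.
\]
Source and target have only the type $\Sym^{2k+2}\bC^2$ in common. So this map is a multiple of multiplication followed by $\varphi$. Altogether $\omega\wedge\kappa_{2k}(\xi)$ is, at $q_{1,0}$, a fixed non-zero multiple of $\varphi[\Psi(\xi g_\gamma)](1,g^p)$ times the invariant volume form.

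The form $\kappa_{2k}$ is equivariant, and $a_t$ acts trivially on $\cL$. So the corresponding value at $q_{g,t}$ is $\varphi[\Psi(g^{-1}\xi g_\gamma a_t)](g,g^p)$. We insert this in \eqref{pairing} and integrate over $X_U\times\bR_+$ first. By \eqref{lift} the result is a constant non-zero multiple of $F(g_\gamma a_t,h_f)$.
\end{proof}

\section{Non-vanishing of the transfer}
\label{section:proof}

It remains to find an admissible $\gamma$ with non-zero period. We begin with a geodesic that joins two cusps.

\begin{lemma}
\label{lemma:symbol}
There is an $h_f\in\GL_2(\bA_f)$ such that $\int_\bR F(a_t,h_f)\,dt\ne0$.
\end{lemma}

\begin{proof} By Lemma \ref{lemma:gj} we may replace $F$ by $F_0=|\det|_K^{(k+2)/2}\,X\varphi[e_2^{2k+2}]\in\pi_0$. In the Kirillov model $n(b)$ acts on functions of $a\in\bC^*$ as multiplication by $e^{2\pi i(ab+\bar a\bar b)}$. So $X$ acts as multiplication by $2\pi i\bar a$. Hence the archimedean Whittaker function of $F_0$ satisfies
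\[
W_\infty\mat{te^{i\theta}}001\,\doteq\,e^{-i(k+2)\theta}\,t^{k+3}K_{k+1}(4\pi t).
\]
Choose a unitary Hecke character $\nu$ of $K$ with $\nu_\infty(te^{i\theta})=e^{i(k+2)\theta}$. By Thm.\ \ref{theorem:rohrlich} we can multiply it by a ray class character so that $L(\frac12,\pi_0\otimes\nu)\ne0$. The archimedean zeta integral of $W_\infty$ against $\nu_\infty$ at $s=\frac12$ is a non-zero multiple of $\int_0^\infty t^{k+3}K_{k+1}(4\pi t)\,d^\times t>0$.

At the finite primes we can choose vectors whose zeta integrals equal the local $L$-factors. The Euler product expansion of Hecke's integral (\cite{jl}, \S11) then gives a form $F_1\in\pi_0$, with the same archimedean component as $F_0$, such that
\[
\int_{K^*\backslash\bA_K^*}F_1\mat a001\,\nu(a)\,d^\times a\,\ne\,0.
\]
The form $F_1$ is a finite linear combination of translates of $F_0$ by $\GL_2(\bA_f)$. The integral converges absolutely, and the centre of $\GL_2(\bC)$ acts trivially on $\pi_0$. Integrating first over $\bR_+\subseteq\bC^*$ proves the assertion.
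\end{proof}

\begin{prop}
\label{prop:geodesic}
Let $h_f$ be as in Lemma \ref{lemma:symbol}. Then $\int_0^lF(g_\gamma a_t,h_f)\,dt\ne0$ for some admissible $\gamma$.
\end{prop}

\begin{proof} Write $f(g)=F(g,h_f)$ for $g\in\SL_2(\bC)$. Choose $N\ge1$ such that the principal congruence subgroup of level $N$ of $\SL_2(\cO_K)$ lies in $h_fUh_f^{-1}$. Then $f$ is a cusp form for this subgroup, and $f(gr_\theta)=e^{-i(k+2)\theta}f(g)$ by \eqref{raising}. Put
\[
I_1=\int_\bR f(a_t)\,dt\,\ne\,0,\qquad I_2=\int_\bR f(wa_t)\,dt.
\]
The arguments of the elements of $\cO_K$ are dense. So there is a non-zero $\alpha\in\cO_K$ whose argument $\theta$ satisfies
\begin{equation}
\label{limit}
\int_\bR f(r_\theta a_t)\,dt+\int_\bR f(r_\theta wa_t)\,dt\,=\,e^{-i(k+2)\theta}I_1+e^{i(k+2)\theta}I_2\,\ne\,0.
\end{equation}
For positive multiples $n_1,n_2$ of $N$ put $b_i=n_i|\alpha|$ and
\[
\gamma\,=\,n(n_1\alpha)\,\bar n(n_2\bar\alpha)\,=\,r_\theta\,\gamma_0\,r_\theta^{-1},\qquad\gamma_0=n(b_1)\,\bar n(b_2)\in\SL_2(\bR).
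\]
Then $\tau=2+b_1b_2\in\bZ$ and $\tau^2-4=b_1b_2(b_1b_2+4)$. Hence $\gamma$ is admissible whenever $\ord_p(b_1b_2)$ is odd and at least $3$. There are such pairs with both $n_1$ and $n_2$ arbitrarily large. We take $g_\gamma\in r_\theta\SL_2(\bR)$, and we claim that the period tends to \eqref{limit} as $n_1,n_2\to\infty$.

We view $g\mapsto f(r_\theta g)$, $g\in\SL_2(\bR)$, as a function on the unit tangent bundle of the upper half plane. It is invariant under $n(b_1)$ and $\bar n(b_2)$. The period is its integral over a fundamental segment of the axis $\mathfrak a$ of $\gamma_0$. This axis runs from $x_-$ to $x_+$, where
\[
x_\pm=\frac{b_1}2\left(1\pm\sqrt{1+\frac4{b_1b_2}}\,\right),\qquad x_++x_-=b_1,\qquad\frac1{x_+}+\frac1{x_-}=-b_2.
\]
Let $P_1$ be the point of $\mathfrak a$ with $\Real(1/P_1)=-b_2/2$, and let $P_2$ be the point with $\Real(P_2)=b_1/2$. Thus $P_2$ is the highest point of $\mathfrak a$, and $-1/P_1$ is the highest point of $w\mathfrak a$.

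The geodesic $\bar n(b_2)\mathfrak a=n(-b_1)\mathfrak a$ is the mirror image of $\mathfrak a$ in the imaginary axis. Moreover $n(-b_1)P_2=-\overline{P_2}$ and $\bar n(b_2)P_1=-\overline{P_1}$. So the segment from $P_1$ to $\gamma_0P_1$ consists of the arc from $P_1$ to $P_2$, followed by the translate under $n(b_1)$ of the arc from $-\overline{P_2}$ to $-\overline{P_1}$. The period is the sum of the integrals over these two arcs.

Parametrize both arcs by arc length $t$, with $t=0$ on the unit circle. As $b_1,b_2\to\infty$ we have $x_-\to0$ and $x_+\to\infty$. So the arcs converge, locally uniformly in $t$, to the imaginary axis traversed upwards and downwards respectively. On a semicircle of radius $\rho$ the height at distance $s$ from the highest point is $\rho/\cosh s$. It follows that the point $\zeta$ with parameter $t$ on either arc satisfies
\[
\max\big(\Imag(\zeta),\Imag(-1/\zeta)\big)\,\ge\,e^{|t|}/4
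\]
once $b_1$ and $b_2$ are large. Since $f$ decays rapidly at the cusps $\infty$ and $0$, the integrands are $O(e^{-|t|})$, uniformly in $b_1$ and $b_2$. The claim follows by dominated convergence.
\end{proof}

\begin{proof}[Proof of Thm.\ \ref{theorem:main}] Normalize $\pi$ as in section \ref{section:ss}. Choose $\mu$ and $\Phi$ by Lemma \ref{lemma:gj}, $h_f$ by Lemma \ref{lemma:symbol} and $\gamma$ by Prop.\ \ref{prop:geodesic}. Let $A$ be the abelian surface attached to $\gamma$. By Thm.\ \ref{theorem:period} the class $\Eis(\gamma)$ pairs non-trivially with the $\lambda$-eigenclass $z$. The theorem now follows from Prop.\ \ref{prop:reduction}.
\end{proof}

\begin{proof}[Proof of Cor.\ \ref{coro:modp}] Let $\fm_\lambda$ be the maximal ideal of $\bT\otimes\cO_E$ defined by the reduction of $\lambda$. For some $n$ the component of $c$ modulo $p^n$ is non-zero. It comes from the finite module $H^1(X^D_{U^pU'_p},\cO_E/p^n)$ for some $U'_p$. Hence $\fm_\lambda$ lies in the support of this module. Filtering the coefficients shows that it also lies in the support of $H^1(X^D_{U^pU'_p},\bF)$, where $\bF$ is the residue field of $E$. This space is finite-dimensional, so it contains a non-zero vector killed by $\fm_\lambda$.
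\end{proof}

\end{document}
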